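\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\enu[1]{\smallskip\newline\makebox[7mm][l]{\rm(#1)}}

\newcommand\Ad{\operatorname{Ad}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Dhat{{\hat\Delta}}
\newcommand\Dop{{\Delta}^{\rm op}}
\newcommand\eps{\varepsilon}
\newcommand\bra[1]{\langle #1|}
\newcommand\ket[1]{|#1\rangle}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\JJ}{{\mathcal J}}
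\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Sy}{{\mathcal S}}
\newcommand{\TT}{{\mathcal T}}

\begin{document}

\title[Regular multiplicative unitaries]{Haar weights for regular multiplicative unitaries}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every regular multiplicative unitary in the sense of Baaj and Skandalis comes from a locally compact quantum group in the sense of Kustermans and Vaes. Neither irreducibility nor any analytic property of the antipode is assumed. The main step is to show that the antipode is closable. For this we use a spectral radius argument, of the kind familiar from automatic continuity theory, for compact operators that preserve two different dense subspaces of the algebra of compact operators. It follows that a regular multiplicative unitary is biregular and becomes modular after amplification, and that the Takesaki--Takai duality and the theory of cocycle deformations apply to its legs.
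\end{abstract}

\maketitle

\section*{Introduction}

Let $\HH$ be a finite dimensional Hopf algebra and $W\in\HH\otimes\HH^*$ be the canonical element. If we let $\HH$ and $\HH^*$ act on $\HH$ by multiplication and convolution, then $W$ becomes an invertible operator satisfying the pentagon equation
\begin{equation}\label{epent}
W_{12}W_{13}W_{23}=W_{23}W_{12}.
\end{equation}
Conversely, every invertible solution of \eqref{epent} on a finite dimensional space comes from a Hopf algebra~\cite{Da,Mi}. It consists of the operators $(\iota\otimes\omega)(W)$, its coproduct is $\Delta(x)=W^{-1}(1\otimes x)W$, and its antipode is
\begin{equation}\label{eanti}
S\big((\iota\otimes\omega)(W)\big)=(\iota\otimes\omega)(W^{-1}).
\end{equation}
Like any finite dimensional Hopf algebra, it has an integral~\cite{LS}. So in finite dimensions the whole structure of a quantum group is a consequence of one equation.

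Baaj and Skandalis~\cite{BS} based an analytic theory on unitary solutions of~\eqref{epent}, the multiplicative unitaries. In infinite dimensions the equation alone is too weak, see~\cite{BSV}. Their additional axiom is regularity: the operators $(\iota\otimes\omega)(\Sigma W)$, where $\Sigma$ is the flip, should span a dense subspace of the compact operators. They showed that the two legs of a regular multiplicative unitary are C$^*$-bialgebras with cancellation. They obtained Haar weights in the commutative case and for unitaries of compact or discrete type, and they proved their duality theorem under two more assumptions, biregularity and irreducibility. As far as we know, it has remained open whether regularity implies the existence of Haar weights, or even of a polar decomposition of the antipode.

Later approaches put these properties into the axioms. Woronowicz~\cite{Wo1} introduced manageability, which amounts to postulating a polar decomposition of the antipode; see also~\cite{SW}. Kustermans and Vaes~\cite{KV,KVvN} defined locally compact quantum groups by postulating the Haar weights. Both classes contain nonregular examples~\cite{Ba,BSV}. Haar weights have been constructed for many particular multiplicative unitaries, for instance in \cite{VD1,Wo2} and recently in~\cite{DJM}, and the general problem is discussed in~\cite[Section~5.5]{VD2}. Meanwhile regularity has kept its role as the hypothesis under which C$^*$-algebraic crossed products behave well. In the work of Neshveyev and Tuset~\cite{NT} on cocycle deformations, for example, it is imposed in addition to the axioms of Kustermans and Vaes. We show that it implies these axioms.

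\begin{maintheorem}
Let $W$ be a regular multiplicative unitary on a separable Hilbert space $H$. Let $M$ be the von Neumann algebra generated by the operators $(\iota\otimes\omega)(W)$, and put $\Delta(x)=W^*(1\otimes x)W$. Then $G=(M,\Delta)$ is a regular locally compact quantum group. If $W_G\in M\bar\otimes L^\infty(\hat G)$ is its multiplicative unitary, then $W=(\iota\otimes\hat\pi)(W_G)$ for a faithful normal representation $\hat\pi$ of $L^\infty(\hat G)$ on $H$.
\end{maintheorem}

The heart of the proof is that the map $S$ in \eqref{eanti} is closable. Closability asks for a large supply of exact identities $(\mu\otimes\iota)(W^*)=(\nu\otimes\iota)(W)$, whereas regularity only provides approximations. To get from one to the other we consider the algebra $\KK$ of compact operators on $H\otimes H$ as a Banach space, with the convolution operators coming from conjugation by $W$. It has two natural dense subspaces, which are adjoint to each other. On one of them the norm of a convolution operator is controlled by the norm of the corresponding slice $x$ of $W$, and on the other by the norm of $S(x)$. We find enough compact operators on $\KK$ that preserve both subspaces. The spectral radius of such an operator is bounded by each of the two norms. If $S$ were not closable, the three circles theorem would force all these spectral radii to vanish, which is not the case.

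This last step is modelled on the proofs of Johnson's uniqueness of norm theorem by Aupetit~\cite{Au} and Ransford~\cite{Ra}. We use several other known ideas. The scaling group and the unitary antipode are obtained from a polar decomposition, as in~\cite[Section~5]{KV}. The auxiliary copy of $L^2(\R)$ in Section~\ref{s4} plays the same role as in~\cite{SW}. The invariance of a weight of the form $\Tr(Q\cdot Q)$ was discovered by Woronowicz~\cite{Wo2} and exploited by Van Daele~\cite{VD1}. Their formula need not give a semifinite weight on $M$, so we use it to build an invariant weight on a stabilization of $M$, and then remove the stabilization by modular theory.

\smallskip

Section~\ref{s1} fixes the notation and lists the results we rely on. Closability of the antipode is proved in Section~\ref{s2}, and its polar decomposition is obtained in Section~\ref{s3}. The Haar weights are constructed in Section~\ref{s4}. In Section~\ref{s5} we complete the proof of the theorem and draw some consequences. Section~\ref{s6} contains a few questions that our method leaves open.

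\bigskip

\section{Preliminaries}\label{s1}

Scalar products are linear in the first variable. Square brackets denote closed linear spans. For a normal functional $\omega$ we put $\bar\omega(x)=\overline{\omega(x^*)}$, and call $\omega$ hermitian if $\bar\omega=\omega$. We write $\omega_{\xi,\eta}$ for the functional $(\cdot\,\xi,\eta)$.

\subsection{Multiplicative unitaries}
We fix a nonzero separable Hilbert space $H$, and $K$ stands for the compact operators on $H$. A vector $\xi\in H$ defines an operator $\ket\xi\colon\C\to H$ with adjoint $\bra\xi$. We use the leg notation also for bras and kets. An expression containing them is an operator from the tensor product of the legs that carry no ket into the tensor product of the legs that carry no bra, the legs being taken in increasing order.

Let $W$ be a multiplicative unitary on $H$, that is, a unitary on $H\otimes H$ satisfying~\eqref{epent}. For $\xi,\eta\in H$ put
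$$
c(\eta,\xi)=\bra\eta_1W_{12}\ket\xi_2=(\iota\otimes\omega_{\xi,\eta})(\Sigma W)\in B(H),
$$
and let $\CC$ be the linear span of these operators. The unitary $W$ is called {\em regular} if $[\CC]=K$. Since $(\ket\alpha\bra\eta\otimes1)W(1\otimes\ket\xi\bra\beta)=\Sigma\,(c(\eta,\xi)\otimes\ket\alpha\bra\beta)$, this is the same as
\begin{equation}\label{ereg}
[(K\otimes1)W(1\otimes K)]=K\otimes K.
\end{equation}
The dual multiplicative unitary $\hat W=\Sigma W^*\Sigma$ is then regular as well.

{\em From now on $W$ is a regular multiplicative unitary on $H$.} We need the following results of Baaj and Skandalis~\cite[Propositions~3.5 and~3.6]{BS}: the spaces
$$
A=[(\iota\otimes\omega)(W)\mid\omega\in B(H)_*]\ \ \text{and}\ \ \hat A=[(\omega\otimes\iota)(W)\mid\omega\in B(H)_*]
$$
are nondegenerate C$^*$-subalgebras of $B(H)$, and $W$ is a multiplier of $A\otimes\hat A$, hence also of $K\otimes\hat A$. Put $M=A''$ and $\hat M=\hat A''$. For $x\in B(H)$ define
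$$
\Delta(x)=W^*(1\otimes x)W\ \ \text{and}\ \ \delta(x)=W(x\otimes1)W^*.
$$
The pentagon equation takes the forms
\begin{equation}\label{ebichar}
(\Delta\otimes\iota)(W)=W_{13}W_{23}\ \ \text{and}\ \ (\iota\otimes\delta)(W)=W_{12}W_{13}.
\end{equation}
So $\Delta$ is a coassociative normal homomorphism $M\to M\bar\otimes M$, and similarly for $\delta$ on $\hat M$. The dual coproduct $\Dhat$ is the opposite of $\delta|_{\hat M}$. Applying slice maps to the first leg of the identity $(K\otimes K\otimes1)W_{12}W_{13}=(K\otimes K\otimes1)W_{13}$, and then taking adjoints, we get
\begin{equation}\label{edens}
[(K\otimes1)\delta(\hat A)]=K\otimes\hat A=[\delta(\hat A)(K\otimes1)].
\end{equation}

\subsection{Locally compact quantum groups}
Following~\cite{KVvN}, the pair $(M,\Delta)$ is a locally compact quantum group if there are n.s.f. (normal semifinite faithful) weights $\varphi$ and $\psi$ on $M$ such that
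$$
\varphi((\omega\otimes\iota)\Delta(x))=\omega(1)\varphi(x)\ \ \text{and}\ \ \psi((\iota\otimes\omega)\Delta(y))=\omega(1)\psi(y)
$$
for all $\omega\in M_*^+$ and all $x,y\in M_+$ with $\varphi(x)<\infty$ and $\psi(y)<\infty$. Such a quantum group $G$ has a multiplicative unitary $W_G\in M\bar\otimes L^\infty(\hat G)$ on the GNS-space $L^2(G)$ of $\varphi$, with $\Delta(x)=W_G^*(1\otimes x)W_G$. It is manageable~\cite[Section~6]{KV}. The unitary antipodes $R_G$ and $R_{\hat G}$ are implemented by the modular conjugations of $\hat G$ and $G$, respectively, and $(R_G\otimes R_{\hat G})(W_G)=W_G$. One says that $G$ is regular if $W_G$ is regular.

\subsection{Analytic extensions}\label{ssAn}
Let $\tau$ be a $\sigma$-weakly continuous one-parameter group of automorphisms of a von Neumann algebra $N$. We write $x\in D(\tau_{-i/2})$ if $t\mapsto\tau_t(x)$ extends to a bounded $\sigma$-weakly continuous function on the strip $-1/2\le\operatorname{Im}z\le0$ that is analytic in the interior. The space $D(\tau_{-i/2})$ is an algebra, and $\tau_{-i/2}$ is multiplicative on it. If $\tau_t=\Ad P^{it}$ for a positive nonsingular operator $P$, and $x,y\in N$ satisfy $yP^{1/2}\subset P^{1/2}x$, then $x\in D(\tau_{-i/2})$ and $\tau_{-i/2}(x)=y$, see~\cite{CZ}.

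A functional $\omega\in N_*$ is called {\em analytic} if $t\mapsto\omega\tau_t$ extends to an entire $N_*$-valued function $z\mapsto\omega\tau_z$. Such functionals are norm dense in $N_*$. For them the norm of $\omega\tau_z$ depends only on $\operatorname{Im}z$, we have $\overline{\omega\tau_z}=\bar\omega\tau_{\bar z}$, and $(\omega\tau_{-i/2})(x)=\omega(\tau_{-i/2}(x))$ for $x\in D(\tau_{-i/2})$.

For the modular theory of weights we refer to~\cite[Chapters~VII and~VIII]{Ta}.

\bigskip

\section{Closability of the antipode}\label{s2}

For $\omega\in B(H)_*$ put
$$
x_\omega=(\omega\otimes\iota)(W)\ \ \text{and}\ \ y_\omega=(\omega\otimes\iota)(W^*)=x_{\bar\omega}^*.
$$
Each of these two families is a dense subspace of $\hat A$. This section is devoted to the following result.

\begin{theorem}\label{tclos}
The $\sigma$-weak closure of the space $\GG=\{(x_\omega,y_\omega)\mid\omega\in B(H)_*\}$ in $B(H)\oplus B(H)$ contains no element $(0,y)$ with $y\ne0$.
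\end{theorem}

\subsection{Two dense subspaces}
Let $\KK=K\otimes K$ be the algebra of compact operators on $H\otimes H$, and let $\Sy$ be the space of trace class operators on $H\otimes H$ with the trace norm. For $\Upsilon,\Xi\in H\otimes H$ consider the operator
$$
b(\Upsilon,\Xi)=\bra\Upsilon_{12}\,W_{23}W_{12}\,\ket\Xi_{34}
$$
on $H\otimes H$. Its norm is at most $\|\Upsilon\|\,\|\Xi\|$. Hence there is a unique linear contraction $\Pi_1\colon\Sy\to B(H\otimes H)$ such that $\Pi_1(\ket\Xi\bra\Upsilon)=b(\Upsilon,\Xi)$. For elementary tensors we have
$$
b(\zeta\otimes\eta,\xi\otimes\zeta')=\big(c(\eta,\xi)\otimes\ket{\zeta'}\bra\zeta\big)\Sigma W.
$$
By regularity, the image of $\Pi_1$ is therefore a dense subspace of $\KK$. The same is true for the linear contraction
$$
\Pi_2(t)=\Pi_1(t^*)^*.
$$

For $k\in B(H)$, $\omega\in B(H)_*$ and $b\in B(H\otimes H)$ define
$$
\gamma(k)=W^*(k\otimes1)W\ \ \text{and}\ \ E_\omega(b)=(\omega\otimes\iota\otimes\iota)\big(W_{12}(1\otimes b)W_{12}^*\big).
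$$

\begin{lemma}\label{lsymb}
For all $t\in\Sy$, $k\in B(H)$ and $\omega\in B(H)_*$ we have:
\enu{i} $\Pi_1(t)\gamma(k)=\Pi_1(t(k\otimes1))$ and $(1\otimes k)\Pi_1(t)=\Pi_1((1\otimes k)t)$;
\enu{ii} $E_\omega(\Pi_1(t))=\Pi_1(t\,\delta(y_\omega))$;
\enu{iii} for every $c\in\CC$ there are bounded operators $\Theta_c$ and $\Theta'_c$ on $\Sy$ such that
$$
\gamma(c)\Pi_1(t)=\Pi_1(\Theta_c(t))\ \ \text{and}\ \ \Pi_1(t)(1\otimes c)=\Pi_1(\Theta'_c(t)).
$$
\end{lemma}

\bp It is enough to consider $t=\ket\Xi\bra\Upsilon$.

\smallskip

(i) The first identity holds because $W_{23}W_{12}\gamma(k)_{12}=k_1W_{23}W_{12}$. The second holds because $W_{23}W_{12}$ acts trivially on the fourth leg.

\smallskip

(ii) Give the number $0$ to the leg on which $\omega$ is evaluated. Then $E_\omega(b(\Upsilon,\Xi))$ is obtained by applying $\omega$ to
$$
\bra\Upsilon_{12}\,W_{03}W_{23}W_{12}W_{01}^*\,\ket\Xi_{34}.
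$$
By the pentagon equation, $W_{12}W_{01}^*=W_{02}^*W_{01}^*W_{12}$ and $W_{03}W_{23}W_{02}^*=W_{02}^*W_{23}$. Hence
$$
W_{03}W_{23}W_{12}W_{01}^*=W_{02}^*W_{01}^*\cdot W_{23}W_{12}.
$$
By \eqref{ebichar}, applying $\omega$ to $W_{02}^*W_{01}^*$ gives $\delta(y_\omega)$.

\smallskip

(iii) We may assume that $c=c(\eta,\xi)$. Fix an orthonormal basis $\{e_n\}_n$ of $H$. Given vectors $\Upsilon'=\sum_n\Upsilon'_n\otimes e_n$ and $\Xi'=\sum_ne_n\otimes\Xi'_n$ in $H^{\otimes3}$, we have
\begin{equation}\label{efive}
\bra{\Upsilon'}_{123}\,W_{24}W_{12}\,\ket{\Xi'}_{345}=\Pi_1(t'),\ \ \text{where}\ \ t'=\sum_n\ket{\Xi'_n}\bra{\Upsilon'_n},
\end{equation}
and $\|t'\|_1\le\|\Upsilon'\|\,\|\Xi'\|$ by the Cauchy--Schwarz inequality. So it suffices to bring both products to the form \eqref{efive}, with $\Upsilon'$ a bounded linear function of $\Upsilon$ and $\Xi'$ a bounded linear function of $\Xi$.

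For the first product, using $W_{45}^*W_{34}W_{35}=W_{34}W_{45}^*$ and $W_{34}W_{23}=W_{23}W_{24}W_{34}$, we get
\begin{align*}
\gamma(c)\,b(\Upsilon,\Xi)&=\bra\Upsilon_{12}\bra\eta_3\,W_{45}^*W_{34}W_{35}W_{23}W_{12}\,\ket\Xi_{35}\ket\xi_4\\
&=\bra\Upsilon_{12}\bra\eta_3\,W_{23}\cdot W_{24}W_{12}\cdot W_{34}W_{45}^*\,\ket\Xi_{35}\ket\xi_4.
\end{align*}
For the second, using $W_{13}W_{23}=W_{12}^*W_{23}W_{12}$ and again $W_{34}W_{23}=W_{23}W_{24}W_{34}$, we get
\begin{align*}
b(\Upsilon,\Xi)(1\otimes c)&=\bra\Upsilon_{13}\bra\eta_2\,W_{34}W_{13}W_{23}\,\ket\xi_3\ket\Xi_{45}\\
&=\bra\Upsilon_{13}\bra\eta_2\,W_{12}^*W_{23}\cdot W_{24}W_{12}\cdot W_{34}\,\ket\xi_3\ket\Xi_{45}.
\end{align*}
In both cases the factor to the left of $W_{24}W_{12}$ acts only on the legs $1,2,3$, and the factor to the right acts only on the legs $3,4,5$. They can be absorbed into $\Upsilon'$ and $\Xi'$.
\ep

We fix a choice of $\Theta_c$ and $\Theta'_c$ for every $c\in\CC$. By (ii), the maps $E_\omega$ preserve $\KK$. Taking adjoints, and noting that $E_\omega(b)^*=E_{\bar\omega}(b^*)$, we obtain the corresponding identities for $\Pi_2$:
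\begin{equation}\label{epi2}
\begin{gathered}
\gamma(k)\Pi_2(t)=\Pi_2((k\otimes1)t),\qquad \Pi_2(t)(1\otimes k)=\Pi_2(t(1\otimes k)),\\
E_\omega(\Pi_2(t))=\Pi_2(\delta(x_\omega)t),\\
\Pi_2(t)\gamma(c)^*=\Pi_2(\Theta_c(t^*)^*),\qquad (1\otimes c^*)\Pi_2(t)=\Pi_2(\Theta'_c(t^*)^*).
\end{gathered}
\end{equation}

\subsection{Admissible operators and their spectra}

\begin{definition}
An {\em admissible triple} $(T,T_1,T_2)$ consists of a bounded operator $T$ on the Banach space $\KK$ and bounded operators $T_1,T_2$ on $\Sy$ such that $T\Pi_1=\Pi_1T_1$ and $T\Pi_2=\Pi_2T_2$. In this case we also call $T$ admissible. We denote by $\TT$ the set of admissible triples with compact $T$, and by $\JJ$ the norm closure in $B(\Sy)\oplus B(\Sy)$ of the set of pairs $(T_1,T_2)$ with $(T,T_1,T_2)\in\TT$.
\end{definition}

The admissible triples form an algebra, and $\TT$ is an ideal in it. By Lemma~\ref{lsymb} and~\eqref{epi2}, the operators $E_\omega$ are admissible, and for $c\in\CC$ so are the operators of left multiplication by $\gamma(c)$ and $1\otimes c^*$ and of right multiplication by $\gamma(c)^*$ and $1\otimes c$.

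Let $\MM$ be the linear span of the operators $(1\otimes c^*)\gamma(c')$ with $c,c'\in\CC$. By \eqref{ereg},
$$
[\MM]=[(1\otimes K)W^*(K\otimes1)]W=\KK.
$$
For compact $m$ and $m'$ the map $b\mapsto mb{m'}^*$ is a norm limit of maps of finite rank. Thus
\begin{equation}\label{emult}
\text{for $m,m'\in\MM$ the operator $b\mapsto mb{m'}^*$ on $\KK$ is compact and admissible.}
\end{equation}

We write $r(T)$ for the spectral radius of $T$.

\begin{lemma}\label{lspec}
Assume $(T,T_1,T_2)\in\TT$. Then:
\enu{i} $r(T)\le\min\{\|T_1\|,\|T_2\|\}$;
\enu{ii} if $(T_1,0)\in\JJ$, then $r(T)=0$.
\end{lemma}

\bp (i) Let $\lambda\ne0$ be a point of the spectrum of $T$. As $T$ is compact, there is a nonzero $\ell\in\KK^*$ with $\ell T=\lambda\ell$. The functional $\ell\Pi_i$ on $\Sy$ is nonzero, because $\Pi_i$ has dense image, and $(\ell\Pi_i)T_i=\lambda\,\ell\Pi_i$. Hence $|\lambda|\le\|T_i\|$ for $i=1,2$.

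\smallskip

(ii) We use the three circles inequality for the spectral radius~\cite{Ra}: if $p$ is a polynomial with coefficients in a Banach algebra and $s>0$, then
$$
r(p(1))^2\le\sup_{|z|=s}r(p(z))\cdot\sup_{|z|=1/s}r(p(z)).
$$
Given $\eps>0$, choose $(T',T'_1,T'_2)\in\TT$ with $\|T_1-T'_1\|<\eps$ and $\|T'_2\|<\eps$. Put $p(z)=z(T-T')+T'$, so that $p(1)=T$. We estimate $r(p(z))$ by (i), using the second component of the triple for $|z|=s$ and the third for $|z|=1/s$. This gives
$$
r(T)^2\le\big(s\eps+\|T_1\|+\eps\big)\big(s^{-1}(\|T_2\|+\eps)+\eps\big).
$$
Let $\eps\to0$ and then $s\to\infty$.
\ep

\subsection{Proof of Theorem~\ref{tclos}}
For $\omega\in B(H)_*$ and $c,c'\in\CC$ consider the operator
\begin{equation}\label{eF}
F(b)=E_\omega\big(\gamma(c')\,b\,\gamma(c)^*\big)
\end{equation}
on $\KK$. By Lemma~\ref{lsymb} and \eqref{epi2}, it belongs to the admissible triple $(F,F_1,F_2)$ with
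\begin{align*}
F_1(t)&=\Theta_{c'}(t)\,d_1,& d_1&=(c^*\otimes1)\delta(y_\omega),\\
F_2(t)&=d_2\,\Theta_c(t^*)^*,& d_2&=\delta(x_\omega)(c'\otimes1).
\end{align*}
By \eqref{edens}, the elements $d_1$ and $d_2$ lie in $K\otimes\hat A$.

\smallskip

{\em Step 1: a $\sigma$-weakly closed space containing $\GG$.} Let $\GG'$ be the space of all $(x,y)\in B(H)\oplus B(H)$ such that the pair of operators
\begin{equation}\label{epair}
\Big(t\mapsto T_1\big(F_1(t)\delta(y)\big),\ \ t\mapsto T_2\big(\delta(x)F_2(t)\big)\Big)
\end{equation}
belongs to $\JJ$ for all $(T,T_1,T_2)\in\TT$ and all $F$ as in \eqref{eF}. For $(x,y)=(x_\nu,y_\nu)$ this pair completes the compact operator $TE_\nu F$ to an admissible triple. Hence $\GG\subset\GG'$.

We have
$$
d_1\delta(y)=(d_1W)(y\otimes1)W^*\ \ \text{and}\ \ \delta(x)d_2=W(x\otimes1)(W^*d_2),
$$
and $d_1W$ and $W^*d_2$ lie in $K\otimes\hat A$. Multiplication by a compact operator turns bounded strong$^*$ convergence into norm convergence. So on bounded sets the pair \eqref{epair} is a continuous function of $(x,y)$ from the strong$^*$ topology to the norm topology. Therefore the unit ball of $\GG'$ is strongly$^*$ closed, and being convex, it is $\sigma$-weakly closed. By the Krein--\v Smulian theorem, $\GG'$ is $\sigma$-weakly closed.

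It remains to show that $(0,y)\notin\GG'$ for $y\ne0$. Assume the contrary.

\smallskip

{\em Step 2: the operators $TF$ are quasinilpotent.} Fix $(T,T_1,T_2)\in\TT$ and $c'\in\CC$. Consider the closed subspace
$$
D=\Big\{d\in B(H\otimes H)\ \Big|\ \big(t\mapsto T_1(\Theta_{c'}(t)\,d),\ 0\big)\in\JJ\Big\}.
$$
For $\nu\in B(H)_*$ and $c''\in\CC$, the operator $b\mapsto T(E_\nu(b)\gamma(c'')^*)$ belongs to a triple in $\TT$ with second component $t\mapsto T_1(t\,\delta(y_\nu)({c''}^*\otimes1))$. Using this triple in \eqref{epair} with $x=0$, we find that
$$
(c^*\otimes1)\,\delta(y_\omega)\,\delta(y)\,\delta(y_\nu)\,({c''}^*\otimes1)\in D
$$
for all $c,c''\in\CC$ and $\omega,\nu\in B(H)_*$. By regularity and \eqref{edens}, it follows that $D$ contains
$$
[(K\otimes\hat A)\delta(y)(K\otimes\hat A)]=W[(K\otimes\hat A)(y\otimes1)(K\otimes\hat A)]W^*=W([KyK]\otimes\hat A)W^*.
$$
Since $y\ne0$, we have $[KyK]=K$, so the last space is $K\otimes\hat A$. In particular, $d_1\in D$ for all $c$ and $\omega$. This means that $(T_1F_1,0)\in\JJ$, and Lemma~\ref{lspec}(ii) gives $r(TF)=0$.

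\smallskip

{\em Step 3: the contradiction.} By Step~2 and \eqref{emult}, the compact operator $b\mapsto mF(b){m'}^*$ is quasinilpotent for all $m,m'\in\MM$. A norm limit of quasinilpotent compact operators is quasinilpotent, so the same holds for all $m,m'\in\KK$. Take $m=\ket\alpha\bra{\alpha'}$ and $m'=\ket\beta\bra{\beta'}$ with nonzero $\alpha,\beta\in H\otimes H$. Then $\ket\alpha\bra\beta$ is an eigenvector of our operator, with eigenvalue $(F(\ket\alpha\bra\beta)\beta',\alpha')$. All these numbers vanish, so $F=0$.

This is true for every $\omega$, whence $\gamma(c')b\gamma(c)^*=0$ for all $b\in\KK$ and $c,c'\in\CC$. As $\CC\ne0$, this is impossible. Theorem~\ref{tclos} is proved.\qed

\bigskip

\section{The scaling group and the unitary antipode}\label{s3}

\subsection{Real subalgebras}
Denote by $\Gamma\subset M$ and $\hat\Gamma\subset\hat M$ the $\sigma$-weak closures of the sets
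$$
\{(\iota\otimes\omega)(W)\mid\omega=\bar\omega\}\ \ \text{and}\ \ \{(\omega\otimes\iota)(W)\mid\omega=\bar\omega\},
$$
respectively. By \eqref{ebichar} they are real subalgebras, and their complex linear spans are $\sigma$-weakly dense in $M$ and $\hat M$. We claim that
\begin{equation}\label{ereal}
\Gamma\cap i\Gamma=0\ \ \text{and}\ \ \hat\Gamma\cap i\hat\Gamma=0.
\end{equation}
Indeed, an element $y\in\hat\Gamma\cap i\hat\Gamma$ is the $\sigma$-weak limit of nets $x_{\omega_k}$ and $ix_{\nu_l}$ with hermitian $\omega_k$ and $\nu_l$. For $\omega=\omega_k-i\nu_l$ we then have $x_\omega\to0$ and $y_\omega=x_{\omega_k}^*+(ix_{\nu_l})^*\to2y^*$. So $y=0$ by Theorem~\ref{tclos}. The same argument for $\hat W$ gives $\Gamma^*\cap i\Gamma^*=0$.

By a {\em closed involution} on a Hilbert space we mean a closed densely defined antilinear operator $Z$ with $Z^{-1}=Z$. Its polar decomposition has the form $Z=IP^{1/2}$, where $P$ is positive and nonsingular, $I$ is antiunitary, $I^2=1$ and $IPI=P^{-1}$.

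\begin{lemma}\label{linv}
Let $N$ be a von Neumann algebra and $\Gamma\subset N$ be a $\sigma$-weakly closed real subalgebra such that $\Gamma\cap i\Gamma=0$ and $\Gamma+i\Gamma$ is $\sigma$-weakly dense in $N$. Then $N$ has a faithful normal unital representation on a Hilbert space with a closed involution $Z$ such that $xZ\subset Zx$ for all $x\in\Gamma$.
\end{lemma}

\bp Take $\mu\in N_*$ that is real on $\Gamma$. Write $\mu=(\sigma(\cdot)\xi,\eta)$, where $\sigma$ is a normal representation with cyclic vector $\xi$. Let $D$ be the closure of the real subspace $\sigma(\Gamma)\xi$. It is invariant under $\sigma(\Gamma)$, and $D+iD$ is dense. The closed complex subspace $D\cap iD$ is invariant under $\sigma(\Gamma+i\Gamma)$, hence under $\sigma(N)$. So its orthogonal complement $H_\mu$ is also invariant under $\sigma(N)$.

Put $D_\mu=D\cap H_\mu$. Then $D=(D\cap iD)\oplus D_\mu$, so $D_\mu\cap iD_\mu=0$ and $D_\mu+iD_\mu$ is dense in $H_\mu$. Therefore $Z_\mu(\alpha+i\beta)=\alpha-i\beta$, for $\alpha,\beta\in D_\mu$, is a closed involution on $H_\mu$, and $\sigma(x)Z_\mu\subset Z_\mu\sigma(x)$ for $x\in\Gamma$. The functional $(\cdot,\eta)$ is real on $D$, so it vanishes on $D\cap iD$. Thus $\eta\in H_\mu$, and $\mu$ is a matrix coefficient of the representation of $N$ on $H_\mu$.

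Now take the direct sum over all $\mu$. If $x\in N$ acts as zero, then $\operatorname{Im}\mu(x)=\operatorname{Im}\mu(ix)=0$ for every $\mu\in N_*$ that is real on $\Gamma$. By the Hahn--Banach theorem, $x\in\Gamma\cap i\Gamma=0$.
\ep

\subsection{Polar decomposition}

\begin{proposition}\label{ppolar}
There are $\sigma$-weakly continuous one-parameter automorphism groups $\tau$ of $M$ and $\hat\tau$ of $\hat M$, and involutive $*$-anti-automorphisms $R$ of $M$ and $\hat R$ of $\hat M$, commuting with $\tau$ and $\hat\tau$ respectively, such that:
\enu{i} $(\tau_t\otimes\hat\tau_t)(W)=W$ and $(R\otimes\hat R)(W)=W$;
\enu{ii} $\Delta\tau_t=(\tau_t\otimes\tau_t)\Delta$ and $\Delta R=(R\otimes R)\Dop$;
\enu{iii} the operators $S=R\tau_{-i/2}$ and $\hat S=\hat R\hat\tau_{-i/2}$ satisfy, for all $\omega\in B(H)_*$,
$$
S\big((\iota\otimes\omega)(W)\big)=(\iota\otimes\omega)(W^*)\ \ \text{and}\ \ \hat S\big((\omega\otimes\iota)(W^*)\big)=(\omega\otimes\iota)(W).
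$$
\end{proposition}

\bp By \eqref{ereal}, Lemma~\ref{linv} applies to $M$ and $\hat M$. In this proof we let these algebras act on the resulting Hilbert spaces, with closed involutions $Z=IP^{1/2}$ and $\hat Z=\hat I\hat P^{1/2}$, and we let $W\in M\bar\otimes\hat M$ act on the tensor product. Decomposing a normal functional $\omega$ into hermitian ones, we get
\begin{equation}\label{eZ}
(\iota\otimes\bar\omega)(W)Z\subset Z(\iota\otimes\omega)(W)\ \ \text{and}\ \ (\bar\omega\otimes\iota)(W)\hat Z\subset\hat Z(\omega\otimes\iota)(W).
\end{equation}
For vector functionals these inclusions give
\begin{align*}
(W(Z\xi\otimes v),\eta\otimes u)&=(Z^*\eta\otimes v,W(\xi\otimes u))&&\text{if}\ \ \xi\in D(Z),\ \eta\in D(Z^*),\\
(W(\eta\otimes\hat Zu),\xi\otimes v)&=(\eta\otimes\hat Z^*v,W(\xi\otimes u))&&\text{if}\ \ u\in D(\hat Z),\ v\in D(\hat Z^*),
\end{align*}
the remaining vectors being arbitrary. Replace $v$ by $\hat Z^*v$ in the first identity and $\eta$ by $Z^*\eta$ in the second. The right hand sides become equal, so
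\begin{equation}\label{eZZ}
(W(Z\xi\otimes\hat Z^*v),\eta\otimes u)=(W(Z^*\eta\otimes\hat Zu),\xi\otimes v).
\end{equation}

The closure of $Z\otimes\hat Z^*$ is the closed involution $Y=(I\otimes\hat I)(P^{1/2}\otimes\hat P^{-1/2})$, and $Y^*$ is the closure of $Z^*\otimes\hat Z$. Hence \eqref{eZZ} means that $(WY\zeta,\zeta')=(Y^*\zeta',W^*\zeta)$ for all $\zeta\in D(Y)$ and $\zeta'\in D(Y^*)$. In other words, $WY\subset YW^*$. Passing to the inverses we get the opposite inclusion, so $Y=WYW$. By uniqueness of the polar decomposition,
$$
W(P^{it}\otimes\hat P^{-it})=(P^{it}\otimes\hat P^{-it})W\ \ \text{and}\ \ (I\otimes\hat I)W^*(I\otimes\hat I)=W.
$$
Put $\tau_t=\Ad P^{it}$, $\hat\tau_t=\Ad\hat P^{-it}$, $R(x)=Ix^*I$ and $\hat R(x)=\hat Ix^*\hat I$. The above identities are exactly~(i). They show that these maps preserve the spaces of slices of $W$, hence they preserve $M$ and $\hat M$. Since $I$ commutes with $P^{it}$, the map $R$ commutes with $\tau_t$, and similarly for $\hat R$.

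Part (ii) follows from (i) and \eqref{ebichar}. For example,
$$
(\Delta R\otimes\hat R)(W)=W_{13}W_{23}=(R\otimes R\otimes\hat R)(W_{23}W_{13})=((R\otimes R)\Dop\otimes\hat R)(W).
$$

Finally, multiplying \eqref{eZ} on the left by $I$ and $\hat I$, we get
\begin{align*}
R\big((\iota\otimes\omega)(W^*)\big)P^{1/2}&\subset P^{1/2}(\iota\otimes\omega)(W),\\
\hat R\big((\omega\otimes\iota)(W^*)\big)\hat P^{1/2}&\subset\hat P^{1/2}(\omega\otimes\iota)(W).
\end{align*}
By Section~\ref{ssAn} this says that $\tau_{-i/2}((\iota\otimes\omega)(W))=R((\iota\otimes\omega)(W^*))$ and $\hat\tau_{i/2}((\omega\otimes\iota)(W))=\hat R((\omega\otimes\iota)(W^*))$, which is (iii).
\ep

\bigskip

\section{Haar weights}\label{s4}

The algebras $M$ and $\hat M$ now act on $H$ again.

\subsection{An invariant weight on a type I factor}
Let $j\colon B(H)\to B(\bar H)$ be the transposition, $j(x)\bar\xi=\overline{x^*\xi}$. Put $L=L^2(\R;\bar H)$ and define normal representations $\rho$ of $M$ and $\hat\rho$ of $\hat M$ on $L$ by
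$$
(\rho(x)f)(s)=jR\tau_s(x)f(s)\ \ \text{and}\ \ (\hat\rho(y)f)(s)=j\hat R\hat\tau_s(y)f(s).
$$
Let $q$ be the positive nonsingular operator on $L$ such that $(q^{it}f)(s)=f(s+t)$, and put $Q=q^{1/2}$. Then $\Ad q^{it}\circ\rho=\rho\tau_t$ and $\Ad q^{it}\circ\hat\rho=\hat\rho\hat\tau_t$. Consider the unitaries
$$
U=(\rho\otimes\iota)(W)\in B(L)\bar\otimes\hat M\ \ \text{and}\ \ V=(\hat\rho\otimes\iota)(W_{21})\in B(L)\bar\otimes M.
$$

\begin{lemma}\label{lV}
We have $(\iota\otimes\Delta)(V)=V_{12}V_{13}$ and $V(\rho(x)\otimes1)V^*=(\rho\otimes\iota)\Delta(x)$ for $x\in M$.
\end{lemma}

\bp The first identity follows from \eqref{ebichar}. For the second, apply the anti-isomorphism $R\otimes j$ to $W^*(1\otimes R(x))W=(R\otimes R)\Dop(x)$, use that $(R\otimes j)(W)=(\iota\otimes j\hat R)(W)$, and flip the legs. For $V_0=(j\hat R\otimes\iota)(W_{21})$ we obtain
$$
V_0(jR(x)\otimes1)V_0^*=(jR\otimes\iota)\Delta(x).
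$$
The fiber of $V$ over $s\in\R$ is $(\iota\otimes\tau_{-s})(V_0)$. So it remains to replace $x$ by $\tau_s(x)$, apply $\iota\otimes\tau_{-s}$ and use Proposition~\ref{ppolar}(ii).
\ep

Let $\theta$ be the n.s.f. weight $\Tr(Q\cdot Q)$ on $B(L)$. Explicitly, choose an orthonormal basis $\{e_n\}_n$ of $L$ in which every vector lies in the spectral subspace of $Q$ for one of the intervals $[2^k,2^{k+1})$, $k\in{\mathbb Z}$. Then $\theta(b)=\sum_n(bQe_n,Qe_n)$. The value of $\theta$ at $\ket\xi\bra\xi$ is $\|Q\xi\|^2$ for $\xi\in D(Q)$, and it is infinite otherwise. The GNS-space $H_\theta$ is the space of Hilbert--Schmidt operators on $L$, with $\Lambda_\theta(b)$ the closure of $bQ$.

For an operator $Y$ on $L\otimes H$ and $\xi,\eta\in L$ we write $Y_{\xi,\eta}=(\bra\xi\otimes1)Y(\ket\eta\otimes1)$. The following lemma is a version of Woronowicz's invariance formula~\cite{Wo2}.

\begin{lemma}\label{ltheta}
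Let $Y$ be one of the unitaries $V$ and $U^*$. Then for every positive $\omega\in B(H)_*$ and every $b\in B(L)_+$ with $\theta(b)<\infty$ we have
$$
\theta\big((\iota\otimes\omega)(Y^*(b\otimes1)Y)\big)=\omega(1)\theta(b).
$$
\end{lemma}

\bp We write the proof for $Y=V$. For $Y=U^*$ one only has to replace $\tau$, $R$, $S$ by $\hat\tau$, $\hat R$, $\hat S$. By Proposition~\ref{ppolar},
\begin{equation}\label{eY0}
S(Y_{\xi,\eta})=(Y_{\eta,\xi})^*\ \ \text{and}\ \ \tau_t(Y_{\xi,\eta})=Y_{q^{it}\xi,q^{it}\eta}
\end{equation}
for all $\xi,\eta\in L$. For $\xi,\eta\in D(Q)$, the function $z\mapsto Y_{q^{i\bar z}Q\xi,q^{iz}\eta}$ extends $t\mapsto\tau_t(Y_{Q\xi,\eta})$ analytically to the strip $-1/2\le\operatorname{Im}z\le0$. Hence
\begin{equation}\label{eY1}
Y_{\xi,Q\eta}=\tau_{-i/2}(Y_{Q\xi,\eta})=R(Y_{\eta,Q\xi})^*.
\end{equation}
Every $b\ge0$ with $\theta(b)<\infty$ is a sum of operators $\ket\xi\bra\xi$ with $\xi\in D(Q)$. So by normality we may assume that $b=\ket\xi\bra\xi$. Then the left hand side in the lemma equals
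$$
\sum_n\omega\big((Y_{\xi,Qe_n})^*Y_{\xi,Qe_n}\big)=\sum_n\omega R\big((Y_{e_n,Q\xi})^*Y_{e_n,Q\xi}\big)=\omega(1)\|Q\xi\|^2,
$$
where the last equality holds because $Y$ is unitary.
\ep

For $\omega\in M_*$ and $b\in B(L)$ put
$$
\beta_\omega(b)=(\iota\otimes\omega)(V^*(b\otimes1)V).
$$
If $\omega$ is a state, then by the Schwarz inequality and Lemma~\ref{ltheta} the formula
$$
l_\omega\Lambda_\theta(b)=\Lambda_\theta(\beta_\omega(b))
$$
defines a contraction on $H_\theta$. By linearity it defines a bounded operator for every $\omega\in M_*$, with $\|l_\omega\|\le2\|\omega\|$. For analytic $\omega$ put
$$
\omega^\sharp=\bar\omega R\tau_{i/2}.
$$
The map $\omega\mapsto\omega^\sharp$ is a bijection of the set of analytic functionals, and $\overline{\omega^\sharp}(x)=\omega(S(x))$ for $x\in D(S)$.

\begin{lemma}\label{ladj}
For analytic $\omega\in M_*$ we have $l_\omega^*=l_{\omega^\sharp}$.
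\end{lemma}

\bp The vectors $\Lambda_\theta(\ket\xi\bra\eta)$ with $\eta\in D(q)$ span a dense subspace of $H_\theta$. For $b=\ket\xi\bra\eta$ and $b'=\ket{\xi'}\bra{\eta'}$ of this form we have
\begin{align*}
(l_\omega\Lambda_\theta(b),\Lambda_\theta(b'))&=(\beta_\omega(b)q\eta',\xi')=\omega\big((V_{\xi,\xi'})^*V_{\eta,q\eta'}\big),\\
(\Lambda_\theta(b),l_{\omega^\sharp}\Lambda_\theta(b'))&=\overline{(\beta_{\omega^\sharp}(b')q\eta,\xi)}=\overline{\omega^\sharp}\big((V_{\eta',q\eta})^*V_{\xi',\xi}\big).
\end{align*}
By \eqref{eY0}, $S(V_{\xi',\xi})=(V_{\xi,\xi'})^*$. By \eqref{eY1}, $(V_{\eta',q\eta})^*=R(V_{Q\eta,Q\eta'})$, and therefore
$$
S\big((V_{\eta',q\eta})^*\big)=\tau_{-i/2}(V_{Q\eta,Q\eta'})=V_{\eta,q\eta'}.
$$
Since $S$ is antimultiplicative, the two scalar products are equal.
\ep

\subsection{An invariant weight on a stabilization of $M$}
Put $\NN=B(L)\bar\otimes M$. For $\omega\in M_*$ and $X\in\NN$ let
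$$
\alpha_\omega(X)=(\iota\otimes\omega\otimes\iota)(\iota\otimes\Delta)(X).
$$
These are the left convolution operators in the variable $M$. The embedding
$$
\Psi\colon\NN\to B(L\otimes H),\qquad\Psi(X)=UVXV^*U^*,
$$
turns them into operators acting only on $B(L)$.

\begin{lemma}\label{lPsi}
For all $\omega\in M_*$ and $X\in\NN$ we have $\Psi(\alpha_\omega(X))=(\beta_\omega\otimes\iota)(\Psi(X))$.
\end{lemma}

\bp Put $X'=VXV^*\in\NN$. By the first identity in Lemma~\ref{lV},
$$
V_{13}(\iota\otimes\Delta)(X)V_{13}^*=V_{12}^*(\iota\otimes\Delta)(X')V_{12}=V_{12}^*W_{23}^*X'_{13}W_{23}V_{12}.
$$
By the second identity and \eqref{ebichar}, $V_{12}U_{13}V_{12}^*=U_{13}W_{23}$, that is, $U_{13}V_{12}^*W_{23}^*=V_{12}^*U_{13}$. So conjugating by $U_{13}$ we get
$$
U_{13}V_{13}(\iota\otimes\Delta)(X)V_{13}^*U_{13}^*=V_{12}^*\Psi(X)_{13}V_{12}.
$$
Now apply $\omega$ to the second leg.
\ep

Fix an orthonormal basis $\{f_n\}_n$ of $H$ and a state $\kappa=\sum_n\lambda_n\omega_{f_n,f_n}$ on $B(H)$ with all $\lambda_n>0$. Define a normal faithful weight on $\NN$ by
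$$
\Phi(X)=\theta\big((\iota\otimes\kappa)\Psi(X)\big).
$$

\begin{proposition}\label{pPhi}
The weight $\Phi$ has the following properties:
\enu{i} it is semifinite;
\enu{ii} $\Phi(\alpha_\omega(X))=\omega(1)\Phi(X)$ for $\omega\in M_*^+$ and $X\in\NN_+$ with $\Phi(X)<\infty$;
\enu{iii} its modular group leaves $B(L)\otimes1$ globally invariant.
\end{proposition}

\bp (i) For $b\ge0$ with $\theta(b)<\infty$, the element $X=V^*(b\otimes1)V$ lies in $\NN$, and $\Psi(X)=U(b\otimes1)U^*$. By Lemma~\ref{ltheta} for $U^*$ we get $\Phi(X)=\theta(b)<\infty$. Letting $b$ increase to $1$, we see that $\Phi$ is semifinite.

\smallskip

(ii) This follows from Lemma~\ref{lPsi} and Lemma~\ref{ltheta} for $V$.

\smallskip

(iii) We argue in the manner of \cite[Section~6]{KV} and \cite[Section~4]{Va}. Let $\NN$ act on the GNS-space $H_\Phi$, with GNS-map $\Lambda_\Phi$ defined on the left ideal ${\mathfrak n}_\Phi=\{X\mid\Phi(X^*X)<\infty\}$. Put $\Psi(X)_{kn}=(\iota\otimes\omega_{f_n,f_k})(\Psi(X))$. Then
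$$
\Phi(X^*X)=\sum_{k,n}\lambda_n\,\theta\big((\Psi(X)_{kn})^*\Psi(X)_{kn}\big).
$$
So the map $\Lambda_\Phi(X)\mapsto(\lambda_n^{1/2}\Lambda_\theta(\Psi(X)_{kn}))_{k,n}$ extends to an isometry of $H_\Phi$ into a direct sum of copies of $H_\theta$. By Lemma~\ref{lPsi}, the maps $\alpha_\omega$ preserve ${\mathfrak n}_\Phi$, and this isometry intertwines the operator
$$
L_\omega\colon\Lambda_\Phi(X)\mapsto\Lambda_\Phi(\alpha_\omega(X))
$$
with a multiple of $l_\omega$. Hence $\|L_\omega\|\le2\|\omega\|$, and by Lemma~\ref{ladj} we have $L_\omega^*=L_{\omega^\sharp}$ for analytic~$\omega$.

Let $Z$ be the closure of $\Lambda_\Phi(X)\mapsto\Lambda_\Phi(X^*)$, so that $\nabla=Z^*Z$ is the modular operator. Since $\alpha_\omega(X)^*=\alpha_{\bar\omega}(X^*)$, we have $L_{\bar\omega}Z\subset ZL_\omega$. For analytic $\omega$, taking adjoints gives $L_{\omega^\sharp}Z^*\subset Z^*L_{\nu}$, where $\nu=(\bar\omega)^\sharp=\omega R\tau_{i/2}$. Therefore
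$$
L_{\omega^\sharp}\nabla\subset Z^*L_\nu Z\subset\nabla L_{\bar\nu}.
$$
As $\bar\nu=\omega^\sharp\tau_{-i}$, we have shown that $L_\mu\nabla\subset\nabla L_{\mu\tau_{-i}}$ for every analytic $\mu$.

Take vectors $\xi,\eta$ whose spectral supports with respect to $\nabla$ are compact subsets of $(0,\infty)$. The entire function
$$
z\mapsto(L_{\mu\tau_z}\nabla^{-iz}\xi,\nabla^{-i\bar z}\eta)
$$
is bounded on horizontal strips, and by the inclusion just proved it has period $i$. So it is constant, whence $\nabla^{it}L_{\mu\tau_t}\nabla^{-it}=L_\mu$ for $t\in\R$. By continuity this holds for all $\mu\in M_*$. Consequently the modular group leaves invariant the algebra
$$
\NN_0=\NN\cap\{L_\mu\mid\mu\in M_*\}'.
$$

It remains to check that $\NN_0=B(L)\otimes1$. Clearly, $B(L)\otimes1\subset\NN_0$. If $X\in\NN_0$, then $\alpha_\mu(XX')=X\alpha_\mu(X')$ for all $X'\in{\mathfrak n}_\Phi$, and by $\sigma$-weak density also for $X'=1$. Thus every slice $x\in M$ of $X$ satisfies $\Delta(x)=1\otimes x$. By Proposition~\ref{ppolar}(ii), the element $x'=R(x)$ then satisfies $\Delta(x')=x'\otimes1$, that is, $(1\otimes x')W=W(x'\otimes1)$. This implies that $x'$ commutes with $\CC$, so it is a scalar by regularity. Hence $X\in B(L)\otimes1$.
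\ep

\subsection{Removing the stabilization}

\begin{theorem}\label{thaar}
The pair $(M,\Delta)$ is a locally compact quantum group.
\end{theorem}

\bp By Proposition~\ref{pPhi}(iii), the modular group $\sigma^\Phi$ restricts to a one-parameter group of automorphisms of $B(L)$. Such a group has the form $\Ad h^{it}$ for a positive nonsingular operator $h$, so it is the modular group of the weight $\Tr_h=\Tr(h^{1/2}\cdot h^{1/2})$.

Take any n.s.f. weight $\chi$ on $M$, and consider the Connes cocycle
$$
u_t=(D\Phi:D(\Tr_h\otimes\chi))_t.
$$
We have $\sigma^\Phi_t=\Ad u_t\circ(\Ad h^{it}\otimes\sigma^\chi_t)$, so $u_t$ commutes with $B(L)\otimes1$. Therefore $u_t=1\otimes v_t$ for a unitary $\sigma^\chi$-cocycle $v$ in $M$. By Connes' converse of the cocycle theorem, there is an n.s.f. weight $\varphi$ on $M$ with $(D\varphi:D\chi)_t=v_t$. The weights $\Phi$ and $\Tr_h\otimes\varphi$ then have the same cocycle with respect to $\Tr_h\otimes\chi$, so they coincide.

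Choose $b\in B(L)_+$ with $\Tr_h(b)=1$. Then $\varphi(x)=\Phi(b\otimes x)$ for all $x\in M_+$. If $\varphi(x)<\infty$ and $\omega\in M_*^+$, then by Proposition~\ref{pPhi}(ii)
$$
\varphi((\omega\otimes\iota)\Delta(x))=\Phi(\alpha_\omega(b\otimes x))=\omega(1)\varphi(x).
$$
So $\varphi$ is left invariant. By Proposition~\ref{ppolar}(ii), the n.s.f. weight $\varphi R$ is right invariant.
\ep

\bigskip

\section{Comparison with the regular representation}\label{s5}

Denote by $G$ the locally compact quantum group $(M,\Delta)$. As $M$ has separable predual, the space $L^2(G)$ is separable.

\subsection{End of the proof of the main theorem}

\begin{proposition}\label{pdual}
There is a normal isomorphism $\hat\pi\colon L^\infty(\hat G)\to\hat M$ such that $W=(\iota\otimes\hat\pi)(W_G)$.
\end{proposition}

\bp This is the usual argument with Fell's absorption principle. By a representation of $G$ we mean a unitary $Y\in M\bar\otimes B(H_Y)$ with $(\Delta\otimes\iota)(Y)=Y_{13}Y_{23}$. Both $W$ and $W_G$ are representations.

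Letting the first leg of $Y$ act on $H$, we can write the defining identity as $W_{12}^*Y_{23}W_{12}=Y_{13}Y_{23}$, that is,
$$
W_{12}Y_{13}=Y_{23}W_{12}Y_{23}^*.
$$
So the representation $W_{12}Y_{13}$ is equivalent to a multiple of $W$. In the same way $(W_G)_{12}Y_{13}$ is equivalent to a multiple of $W_G$. The operation $Y\mapsto(R_G\otimes j)(Y)$, with $j$ the transposition on $B(H_Y)$, is an involution on representations that reverses tensor products and preserves the equivalence class of $W_G$. Hence $Y_{12}(W_G)_{13}$ is also equivalent to a multiple of $W_G$.

Thus $W_{12}(W_G)_{13}$ is equivalent both to a multiple of $W$ and to a multiple of $W_G$. An equivalence between these multiples defines the required isomorphism of the von Neumann algebras generated by the second legs.
\ep

In particular, $A=C_0(G)$ and $\hat A=\hat\pi(C_0(\hat G))$. By \eqref{ebichar}, the isomorphism $\hat\pi$ respects the coproducts.

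Any two faithful normal representations of a von Neumann algebra on separable Hilbert spaces become unitarily equivalent after tensoring with $\ell^2$. So Proposition~\ref{pdual} provides unitaries $u,\hat u\colon L^2(G)\otimes\ell^2\to H\otimes\ell^2$ such that
\begin{equation}\label{estable}
W_{13}=(u\otimes\hat u)(W_G)_{13}(u\otimes\hat u)^*\ \ \text{on}\ \ (H\otimes\ell^2)\otimes(H\otimes\ell^2).
\end{equation}
Condition \eqref{ereg} holds for a unitary if and only if it holds for its amplification by $\ell^2$, and it is not affected by conjugation by a unitary of the form $u\otimes\hat u$. Therefore $W_G$ satisfies \eqref{ereg}, so $G$ is regular. Together with Theorem~\ref{thaar} and Proposition~\ref{pdual}, this proves the theorem stated in the introduction.

Note that the two legs are identified in \eqref{estable} by two unitaries, and we make no claim that they can be chosen equal.

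\subsection{Biregularity and modularity}
Recall from \cite[Section~3]{BS} that $W$ is called biregular if in addition to \eqref{ereg} it satisfies
\begin{equation}\label{ebireg}
[(1\otimes K)W(K\otimes1)]=K\otimes K.
\end{equation}
Modularity is the weakening of manageability introduced in \cite[Definition~2.1]{SW}, in which the two legs may carry different positive operators.

\begin{corollary}
Every regular multiplicative unitary on a separable Hilbert space is biregular, and its amplification by $\ell^2$ is modular.
\end{corollary}

\bp Since $(R_G\otimes R_{\hat G})(W_G)=W_G$ and both unitary antipodes are spatial on $L^2(G)$, conditions \eqref{ereg} and \eqref{ebireg} are equivalent for $W_G$. Condition \eqref{ebireg} passes from $W_G$ to $W$ by \eqref{estable}, for the same reason as \eqref{ereg} did.

The amplification of $W_G$ is manageable. The positive operators and the auxiliary unitary required for modularity can be transported along $u$ and $\hat u$ in \eqref{estable}.
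\ep

\subsection{Crossed products and cocycle deformations}
The multiplicative unitary of a regular locally compact quantum group is regular by definition. So we have the following description of the Hopf C$^*$-algebras of Baaj and Skandalis.

\begin{corollary}
A C$^*$-bialgebra is the first leg of a regular multiplicative unitary on a separable Hilbert space if and only if it is isomorphic to $C_0(G)$ for a regular locally compact quantum group $G$ with separable $L^2(G)$.
\end{corollary}

Every result on regular locally compact quantum groups thus applies to the legs of an arbitrary regular multiplicative unitary. For instance, continuous coactions of $(A,\Delta)$ satisfy the Takesaki--Takai duality in the form recalled in \cite[Section~1.3]{NT}, with no irreducibility assumption on $W$. If $\Omega\in\hat M\bar\otimes\hat M$ is a unitary $2$-cocycle, then $(\hat M,\Omega\Dhat(\cdot)\Omega^*)$ is a locally compact quantum group by De Commer's theorem~\cite{DC}, and any C$^*$-algebra with a continuous coaction of $(A,\Delta)$ has the $\Omega$-deformation constructed in \cite[Section~3]{NT}.

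\bigskip

\section{Open problems}\label{s6}

\subsection{Weaker forms of regularity}
A multiplicative unitary is called semi-regular if $[\CC]\supset K$, see~\cite{Ba}. Does this imply the existence of Haar weights? Is it even enough that $\CC$ be $\sigma$-weakly dense in $B(H)$? In the semi-regular case the operators in \eqref{emult} can be chosen close to compact ones, but this does not suffice for our proof. The triple $(T',T'_1,T'_2)$ in Lemma~\ref{lspec}(ii) comes with no bound on $\|T'\|$, so we cannot control its essential spectrum.

\subsection{Operators of finite rank}
Our construction of the Haar weights is indirect, since it goes through the Hahn--Banach theorem. For a locally compact group the algebra $\{(\iota\otimes\omega)(\Sigma W)\mid\omega\in B(H)_*\}$ contains operators of rank one, and not only approximations to them. Is this true for every regular multiplicative unitary? A positive answer might lead to a formula for the Haar weights in terms of $W$ alone.

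\subsection{Quantum groupoids}
For pseudo-multiplicative unitaries the natural notion of regularity involves compact operators on Hilbert modules over the base. Such operators need not have eigenvalues, so Lemma~\ref{lspec}(i) has no obvious analogue. It would be interesting to know whether the antipode is still closable in that setting.

\bigskip

\end{document}
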